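\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\fb}{\hfill$\Box$}

\begin{document}

\title{\bf Reducing linear cocycles over hyperbolic toral maps and
Kronecker's theorem for solvable Baumslag--Solitar groups and Sol lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\bf Abstract}\end{center}
We describe all elements of Fuglede--Kadison determinant one in the integral
group ring of the abelian-by-cyclic group attached to a hyperbolic integer
matrix. This classifies the principal algebraic actions of zero entropy for
the groups $BS(1,n)$, $|n|\ge2$, and for the lattices $\Z^2\rtimes\Z$ in Sol.

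\section{Introduction}

Let $M$ be a $d\times d$ integer matrix with $\det M\neq0$ and with no
eigenvalue of modulus one. Put $\Lambda:=\bigcup_{n\ge0}M^{-n}\Z^d$ and let
$\Gamma=\Lambda\rtimes\Z$ be the group generated by letters $x^v$
$(v\in\Lambda)$ and $y$ with
$$
x^vx^w=x^{v+w},\qquad y\,x^v\,y^{-1}=x^{Mv}.
$$
For $d=1$ these are the Baumslag--Solitar groups $BS(1,n)$, $|n|\ge2$. For
$M\in SL_2(\Z)$ they are the fundamental groups of the orientable torus
bundles with Sol geometry.

Let $R:=\overline\Z[\Q^d]$ be the ring of finite sums $\sum_{v\in\Q^d}\alpha_vx^v$
whose coefficients are algebraic integers. Let $K$ and $K_\C$ be the fields of
fractions of $R$ and of $\C[\Q^d]$. We view their elements as periodic
functions of $t\in\R^d$ through $x^v=e^{2\pi i\,v\cdot t}$, and write $m(a)$
for the mean value of $\log|a|$. The automorphism $\sigma(x^v):=x^{Mv}$ is then
the substitution $t\mapsto Lt$, where $L$ is the transpose of $M$. An element
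of $R$ is called \emph{cyclotomic} if it is a product of factors
$$
\zeta x^v\quad(v\in\Q^d),\qquad 1-\zeta x^v\quad(0\ne v\in\Q^d),
$$
where each $\zeta$ is a root of unity.

\begin{thm}[Kronecker; \cite{Bo}, \cite{La}, \cite{Sm} for $d>1$]
\label{thm:K}
A nonzero element $a\in\Z[\Z^d]$ has $m(a)\ge0$, with equality if and only if
$a$ is cyclotomic.
\end{thm}

Since $m(a)$ is the entropy of the $\Z^d$-action dual to $\Z[\Z^d]/(a)$
\cite{LSW}, this theorem lists the principal $\Z^d$-actions of zero entropy.
For $0\neq f\in\Z\Gamma$ the entropy of the action dual to
$\Z\Gamma/\Z\Gamma f$ is $\log\det f$, where $\det$ is the Fuglede--Kadison
determinant of the group von Neumann algebra \cite{D1}, \cite{LT}. The
noncommutative Kronecker problem is to describe all $f$ with $\det f=1$. Lind
and Schmidt \cite{LS} raised it for the Heisenberg group, and these $f$ are
also the elements excluded in Lehmer's problem for groups \cite{Lu}.

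The closest earlier result is Deninger's formula \cite{D2} for $\det f$ in
terms of Lyapunov exponents (Theorem \ref{thm:D} below; see also \cite{LS},
and \cite{WWY} for lower bounds). It solves the problem when $f$ has degree at
most one in $y$. From degree two on, one has to decide whether the exponents
of a matrix cocycle vanish, and we know of no earlier solution for an amenable
group of exponential growth.

We solve the problem for all the groups $\Gamma$ above. Let $K[y]$ be the skew
polynomial ring with $ya=\sigma(a)y$. We show that
$f=a_0+a_1y+\dots+a_ry^r\in\Z\Gamma$, $a_0a_r\ne0$, has determinant one
exactly when $a_0$ and $a_r$ are cyclotomic and $f$ is a right divisor in
$K[y]$ of a product of factors
$$
h\,(y^k-c)\,h^{-1},
$$
where $h\in K^\times$ and $c$ is a quotient of cyclotomic elements
(Section \ref{sec:det}, Theorem \ref{thm:main}).

\medskip

The proof rests on the invariance principle of Ledrappier \cite{Le}. Its
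combination with holonomies is due to Bonatti, G\'omez-Mont and Viana
\cite{BGV}. The use of vanishing exponents to construct the holonomies is due
to Viana \cite{Vi}; see also \cite{ADZ}, \cite{Bu}. Those works treat cocycles
that are continuous and invertible, while ours have zeros and poles on the
torus. On the other hand our holonomies are entire functions of exponential
type, and this forces the measurable invariant objects to be rational
(Section \ref{sec:complex}, Theorem \ref{thm:complex}). What remains is the
case of an invariant conformal structure, which we exclude by integrality
(Section \ref{sec:integral}, Theorem \ref{thm:integral}).

\section{Reducing the cocycle: complex case}
\label{sec:complex}

For $A\in GL_r(K_\C)$ put
$$
A_n:=\sigma^{n-1}(A)\cdots\sigma(A)A .
$$
For $g\in GL_r(\C)$ put $\kappa(g):=\|g\|\,\|g^{-1}\|$. This is the norm of
$\Ad g$ acting on matrices with the Hilbert--Schmidt norm. We call $A$
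\emph{neutral} if $\log\kappa(A_n(t))=o(n)$ for almost every $t$, that is, if
all its Lyapunov exponents are equal. We call $A$ \emph{virtually reducible}
if
\begin{equation}
A_kV=\sigma^k(V)
\label{eq:red}
\end{equation}
for some $k\ge1$ and some subspace $0\neq V\subsetneq K_\C^r$.

\medskip

{\bf Remark}\quad The substitution $t\mapsto Nt$ commutes with $L$. So we may
always rescale finitely many given functions to be $\Z^d$-periodic. The map
$L$ is ergodic on $\R^d/\Z^d$, and $\log|a|$ is integrable for
$a\in K_\C^\times$. Hence, for almost every $t$,
\begin{equation}
\sum_{j<n}\log|a(L^jt)|=n\,m(a)+o(n),\qquad \log|a(L^nt)|=o(n).
\label{eq:birk}
\end{equation}
The same holds for the powers of $L$. \fb

\medskip

The next lemma passes from two transverse directions to the whole torus.

\begin{lem}
\label{lem:sep}
Let $\R^d=E_1\oplus E_2$, let $\tau>0$, and let $\phi$ be a measurable
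function on $\R^d/\Z^d$. Suppose that for almost every $t$ and for $i=1,2$
there are entire functions $g,h$ on $E_i\otimes\C$, both $O(e^{\tau|s|})$,
such that $h(0)\ne0$ and
$$
\phi(t+s)=g(s)/h(s)\quad\text{for $s=0$ and for almost all }s\in E_i .
$$
Then $\phi$ agrees almost everywhere with a quotient of trigonometric
polynomials.
\end{lem}

Call $t$ regular if the hypothesis holds at $t$. If $t$ and $t+s$ are both
regular, $s\in E_i$, then the two quotients attached to them are translates of
each other. Therefore
\begin{equation}
h(s)\,\phi(t+s)=g(s).
\label{eq:reg}
\end{equation}

Fix $\beta<1$ with $2\beta^d>1$, and then $\varepsilon>0$ with
$\tau+\pi\beta/\varepsilon<\pi/\varepsilon$. Take a basis of $\R^d$ made of
unit vectors of $E_1$ and $E_2$, and let $\Xi\simeq\Z^d$ be the lattice
spanned by $\varepsilon$ times this basis. Let $\mathcal E\subset\ell^2(\Xi)$
consist of the sequences whose Fourier transform is supported in
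$[-\beta/2,\beta/2]^d\subset\R^d/\Z^d$. Every element of $\mathcal E$ extends
to an entire function of exponential type on $\C^d$, of type at most
$\pi\beta/\varepsilon$ in each coordinate. Consider the operators
$$
\Theta_t:\mathcal E\oplus\mathcal E\to\ell^2(\Xi),\qquad
\Theta_t(P_0,P_1)(\gamma)
:=\frac{P_0(\gamma)-\phi(t+\gamma)P_1(\gamma)}{1+|\phi(t+\gamma)|}.
$$
Their direct integral over the torus is given by a $1\times2$ matrix over the
finite von Neumann algebra $L^\infty(\R^d/\Z^d)\rtimes\Xi$. Its source has von
Neumann dimension $2\beta^d>1$ and its target has dimension $1$. Hence
$\ker\Theta_t\neq0$ for $t$ in a set of positive measure. By Fubini's theorem
we can choose such a $t$ so that all points of $t+a+\Xi$ are regular, both for
$a=0$ and for almost all $a\in E_1$.

Take $0\ne(P_0,P_1)\in\ker\Theta_t$. The relation
\begin{equation}
P_0(s)=\phi(t+s)P_1(s)
\label{eq:P0P1}
\end{equation}
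holds on $\Xi$. Let $\gamma\in\Xi\cap E_2$ and let $g,h$ be attached to
$t+\gamma$ and $E_1$. By (\ref{eq:reg}) the entire function
$h(s)P_0(\gamma+s)-g(s)P_1(\gamma+s)$ vanishes on $\Xi\cap E_1$. Its type in
each coordinate is less than $\pi/\varepsilon$, so it is zero by Carlson's
theorem, applied to one coordinate at a time. Thus (\ref{eq:P0P1}) holds on
$a+(\Xi\cap E_2)$ for almost all $a\in E_1$. The same argument on $a+E_2$ now
gives (\ref{eq:P0P1}) almost everywhere on $\R^d$.

So $P_1\ne0$, and $\phi$ agrees almost everywhere with a $\Z^d$-periodic
quotient of entire functions of exponential type. Fix all the standard
coordinates but one, say $t_j$, at generic values, and suppose that the
resulting function is not constant. By Jensen's formula it takes each value
$O(\rho)$ times in $|t_j|\le\rho$, hence only finitely often modulo $\Z$. By
Picard's theorem it is a rational function of $e^{2\pi it_j}$. Finally, a
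meromorphic function which is rational in each variable separately is rational
(Hurwitz; see \cite[Ch.~IX]{BM}). \fb

\begin{thm}
\label{thm:complex}
Let $A\in GL_r(K)$ be neutral and not virtually reducible. Then there are
$0\ne Q\in R$ and $C>0$ such that
\begin{equation}
\kappa(A_n(t))\le\frac{C}{|Q(t)\,Q(L^nt)|}
\label{eq:bound}
\end{equation}
for all $n$ and almost all $t$.
\end{thm}

After rescaling $t$ and multiplying $A$ by a scalar function, we may assume
that the entries of $A$ lie in $\overline\Q[\Z^d]$ and that $\Delta:=\det A$
satisfies $|\Delta|\le1$ on $\R^d$.

Let $X$ be the compact group dual to $\Lambda$, with its Haar measure. Let $T$
be the automorphism dual to $M$, and $\mathrm{pr}:X\to\R^d/\Z^d$ the
projection. Then $T$ is the natural extension of $L$. The group $\R^d$ acts on
$X$ by translations, and $T(\xi+s)=T\xi+Ls$. We regard $A$ as a function on
$X$. Write $\R^d=E^s\oplus E^u$ for the splitting into the contracted and the
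expanded subspace of $L$. Choose $\theta<1$ such that $L^n|E^s$ and
$L^{-n}|E^u$ are $O(\theta^n)$.

\medskip

\underline{An infinite product.}

Call $\xi\in X$ good if $\Delta(T^n\xi)\ne0$ for all $n\ge0$ and both
$\log|\Delta(T^n\xi)|$ and $\log\kappa(A_n(\xi))$ are $o(n)$. Almost every
point is good, and $T$ maps good points to good points. Let $\xi$ be good and
let $\mathrm{pr}(\xi')=\mathrm{pr}(\xi)+s$ with $s\in E^s$. Put
$$
J(\xi,\xi'):=\lim_{n\to\infty}A_n(\xi)^{-1}A_n(\xi')=\cdots(1+D_1)(1+D_0),
$$
where
$$
D_n:=A_n(\xi)^{-1}A(T^n\xi)^{-1}\bigl(A(T^n\xi')-A(T^n\xi)\bigr)A_n(\xi).
$$
Each $D_n$ is an entire function of $s\in E^s\otimes\C$, and
$$
\|D_n\|\le b_n\bigl(e^{c\theta^n|s|}-1\bigr),\qquad b_n=e^{o(n)},
$$
with $c$ independent of $\xi$. So the product converges locally uniformly.
Since $1+b(e^a-1)\le e^a(1+ab)$ for $a,b\ge0$, we have
$$
\log\|J\|\le\frac{c|s|}{1-\theta}+\sum_n\log(1+cb_n\theta^n|s|)
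=\frac{c|s|}{1-\theta}+o(|s|)\qquad(|s|\to\infty).
$$
Thus $J$ is an entire function of $s$, equal to $1$ at $s=0$, whose
exponential type is bounded independently of $\xi$. The definition gives
\begin{equation}
A(\xi)J(\xi,\xi')=J(T\xi,T\xi')A(\xi'),\qquad
J(\xi,\xi'')=J(\xi,\xi')J(\xi',\xi''),
\label{eq:Jrel}
\end{equation}
the latter when $\xi'$ is also good. Moreover
$\det(1+D_n)=\Delta(T^n\xi')/\Delta(T^n\xi)$ and
$\kappa(J)\le\|J\|^r/|\det J|$. As $\sum\|D_n\|$ converges uniformly for
$|s|\le1$, there is an integer $N(\xi)$ with
\begin{equation}
\kappa(J(\xi,\xi'))\le N\prod_{n<N}|\Delta(T^n\xi')|^{-1}
\qquad(|s|\le1,\ N\ge N(\xi)).
\label{eq:kappaJ}
\end{equation}

\medskip

\underline{Invariant measures.}

By the Markov--Kakutani theorem there is a measurable family of probability
measures $\mu_\xi$ on the real projective space of $\C^r=\R^{2r}$ with
$A(\xi)\mu_\xi=\mu_{T\xi}$ almost everywhere. We use Ledrappier's theorem
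\cite{Le} in the following form.

\begin{quote}\sl
Let $T$ be an ergodic automorphism of a standard probability space. Let $\cB$
be a $\sigma$-algebra with $T^{-1}\cB\subset\cB$, such that the $T^n\cB$
together generate the full $\sigma$-algebra. Let $A$ be a $\cB$-measurable
real matrix cocycle with $\log\|A^{\pm1}\|$ integrable and with all Lyapunov
exponents equal. Then every measurable family of probability measures on
projective space with $A(\xi)\mu_\xi=\mu_{T\xi}$ is $\cB$-measurable modulo
null sets.
\end{quote}

Partition the torus into small cubes, and let $\cB$ be generated by the
sequence of cubes containing $\mathrm{pr}(T^n\xi)$, $n\ge0$. By hyperbolicity,
two points of one atom of $\cB$ have projections differing by some $s\in E^s$
with $|s|\le1$. Two points with the same cubes for all $n\le0$ differ, in $X$,
by a small vector of $E^u$. Two points with the same cubes for all $n\in\Z$
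are equal. So $\cB$ is as in Ledrappier's theorem.

Choose measurably a good point in almost every atom, and let $\xi^*$ be the
point chosen in the atom of $\xi$. Put $G(\xi):=J(\xi^*,\xi)$. By
(\ref{eq:Jrel}) the cocycle
$$
\tilde A(\xi):=G(T\xi)A(\xi)G(\xi)^{-1}=J\bigl((T\xi)^*,T(\xi^*)\bigr)A(\xi^*)
$$
is $\cB$-measurable. It need not be log-integrable, so we induce it on the set
$X_N:=\{\xi: N(\xi^*)\le N\}\in\cB$. By (\ref{eq:kappaJ}), $\log\kappa(G)$ is
integrable on $X_N$. By Kac's formula the first return cocycle of $\tilde A$ on
$X_N$, normalized by $|\det|=1$, is then log-integrable, and its exponents are
all zero. Ledrappier's theorem, applied to the first return map and to
$\cB|X_N$, shows that $G(\xi)\mu_\xi$ is $\cB$-measurable on $X_N$. Letting
$N\to\infty$, we get the same on $X$.

This has two consequences. First, $\mu_\xi$ depends only on
$t=\mathrm{pr}(\xi)$, because $G(\xi)$ and the atom of $\xi$ do. Secondly, for
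each $s\in E^s$,
\begin{equation}
\mu_{\xi+s}=J(\xi,\xi+s)^{-1}\mu_\xi\qquad\text{for almost all }\xi .
\label{eq:hol}
\end{equation}
Indeed, where $\xi$ and $\xi+s$ lie in one atom, this follows from
$G(\xi+s)=G(\xi)J(\xi,\xi+s)$. By the Borel--Cantelli lemma, for almost every
$\xi$ the points $T^n\xi$ and $T^n(\xi+s)$ lie in one atom when $n$ is large.
We return from these points by (\ref{eq:Jrel}).

Now apply the same argument to $T^{-1}$, to $E^u$, to the cubes for $n\le0$,
and to the adjugate matrix of $A\circ T^{-1}$. This cocycle preserves the same
family $\mu$, and it is neutral by the subadditive ergodic theorem. So
(\ref{eq:hol}) also holds for $s\in E^u$, with an entire matrix $J$ that has
the same properties.

\medskip

\underline{Rationality.}

Push the measures forward to $\mathbf P^{r-1}(\C)$. The orbits of $PGL_r(\C)$
on the probability measures on this space are locally closed
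\cite[\S3.2]{Zi}. By ergodicity $\mu_t=g(t)\nu$ for one measure $\nu$ and a
measurable map $g$ to $PGL_r(\C)/H$, where $H$ is the stabilizer of $\nu$. We
have
\begin{equation}
g(Lt)=A(t)g(t),\qquad g(t+s)=J^{-1}g(t)
\label{eq:g}
\end{equation}
for almost all $t$ and almost all $s$ in $E^s$, respectively in $E^u$. By
Furstenberg's lemma \cite[\S3.2]{Zi}, either $H$ is compact, or $H$ permutes
finitely many distinct proper nonzero subspaces $W_1,\dots,W_l$ of one
dimension $j$.

Suppose the latter. Let $\ell(t)\in\mathrm{Sym}^l(\bigwedge^j\C^r)$ be the
product of the Pl\"ucker vectors of the spaces $g(t)W_i$. Normalize it by a
linear form which does not vanish on $\ell(t)$ for almost all $t$; almost
every linear form has this property. By (\ref{eq:g}) the coordinates of $\ell$
satisfy the hypothesis of Lemma \ref{lem:sep}. So they lie in the function
field $\C(x)$ of $(\C^\times)^d$. Over an algebraic closure of $\C(x)$ the form
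$\ell$ is again a product of the Pl\"ucker vectors of $l$ distinct subspaces
$V_1,\dots,V_l$. Their fields of definition generate a finite Galois extension
$F$ of $\C(x)$.

The form $\sigma(\ell)$ is proportional to $A\ell$, so it gives the same field
$F$. Since $\sigma$ is an unramified covering of $(\C^\times)^d$, the branch
divisor of $F$ in $(\C^\times)^d$ equals its own preimage. If $h=0$ is its
reduced equation, then $\sigma(h)$ is $h$ times a unit. The finite set of
differences of exponents of $h$ is therefore permuted by $M$. This set must be
$\{0\}$, so the branch divisor is empty. By purity of the branch locus, $F$
comes from an unramified covering of $(\C^\times)^d$, and hence embeds in
$K_\C$. Thus the $V_i$ are subspaces of $K_\C^r$ with
$\{AV_i\}=\{\sigma(V_i)\}$. This gives (\ref{eq:red}) with $k=l!$, against our
assumption.

So $H$ is compact, and after moving $\nu$ we may assume $H\subset PU(r)$. Put
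$B:=\Ad A$ and $\Omega(t):=\Ad g(t)\,(\Ad g(t))^*$. By (\ref{eq:g}) and Lemma
\ref{lem:sep}, the entries of $\Omega$ lie in $\C(x)$. Moreover
$$
\sigma(\Omega)=B\,\Omega\,B^* ,
$$
where $B$ and $B^*$ have entries in $\overline\Q(x)$. The only
$\sigma$-invariant elements of $\C(x)$ are the constants. So the rational
solutions of this linear equation form a finite dimensional space over $\C$.
This space is stable under $\mathrm{Aut}(\C/\overline\Q)$. Hence the least
common denominator $Q$ of its elements can be taken in $\overline\Z[\Z^d]$. Now
$$
\kappa(g(t))\le\kappa(g(t))^2=\|\Omega(t)\|\le C/|Q(t)|,
$$
and $\kappa(A_n(t))\le\kappa(g(L^nt))\,\kappa(g(t))$ by (\ref{eq:g}). This
proves (\ref{eq:bound}). \fb

\section{Integral case}
\label{sec:integral}

Let $\cO\subset K$ be the ring obtained from $R$ by inverting the cyclotomic
elements. The group $\mathrm{Gal}(\overline\Q/\Q)$ acts on $K$ through the
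coefficients. It commutes with $\sigma$, and both preserve $\cO$.

\begin{thm}
\label{thm:integral}
Let $r\ge2$ and let $A\in GL_r(K)$ satisfy the following conditions.

{\rm (a)} Every Galois conjugate of $A$ is neutral.

{\rm (b)} There is $0\ne q\in R$ such that $q\,\sigma^n(q)\,A_n^{\pm1}$ has
entries in $\cO$ for all $n$.

\noindent
Then $A_kV=\sigma^k(V)$ for some $k\ge1$ and some subspace
$0\ne V\subsetneq K^r$.
\end{thm}

For a spanning matrix of $V$ with prescribed finite support, (\ref{eq:red})
amounts to polynomial equations and inequations over $\overline\Q$ in the
coefficients. By the Nullstellensatz, a solution over $K_\C$ gives one over
$K$. So it is enough to prove that $A$ is virtually reducible, and this
property is shared by the Galois conjugates of $A$.

Suppose that $A$ is not virtually reducible. Then (\ref{eq:bound}) holds for
each of its finitely many conjugates. The estimate persists when $Q$ is
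replaced by a multiple, so we may take one $Q$ for all the conjugates, with
coefficients in $\Z$. After rescaling, $A$, $q$ and $Q$ have exponents in
$\Z^d$ and coefficients in a number field $F$. Put
$$
B:=\Ad A,\qquad p:=q^2Q,\qquad P_n:=p\,\sigma^n(p)\,B_n .
$$
By (b) the entries of $P_n$ lie in $\cO$. By (\ref{eq:bound}) they and their
conjugates are bounded on $\R^d$, uniformly in $n$.

\medskip

\underline{The matrices $P_n$ have few terms.}

A bounded element of $\cO$ lies in $R$. To see this, rescale and write it as
$h/\prod(1-\zeta x^v)$, with $h\in\overline\Z[\Z^d]$ and each $v$ primitive in
$\Z^d$. Boundedness forces $h$ to vanish on the real points of a hypersurface
$\zeta x^v=1$. These are Zariski dense in it, so $1-\zeta x^v$ divides $h$ in
$\overline\Z[\Z^d]$. Cancel this factor and repeat.

Thus the entries of $P_n$ are trigonometric polynomials whose coefficients are
integers of $F$. A nonzero algebraic integer has a conjugate of modulus at
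least one. Parseval's identity, summed over the embeddings of $F$, therefore
gives
\begin{equation}
P_n=\sum_{j=1}^{l}C_{j,n}\,x^{v_{j,n}},
\label{eq:sparse}
\end{equation}
where $l$ is independent of $n$ and the matrices $C_{j,n}$ are bounded. Let $h$
be a common denominator of $B$, and compare Newton polytopes in
$P_n\prod_{j<n}\sigma^j(h)=p\,\sigma^n(p)\,(hB)_n$. This shows that
\begin{equation}
v_{j,n}\in S+MS+\dots+M^nS
\label{eq:newton}
\end{equation}
for a fixed ball $S\subset\R^d$.

\medskip

\underline{A solution at a periodic point.}

Periodic points of $L$ are dense in the torus. Choose one, $t_0\in\Q^d$, with
$p(t_0)\ne0$. Replacing $M$ and $A$ by $M^k$ and $A_k$, we may assume
$Lt_0\equiv t_0$ modulo $\Z^d$. The matrix $B=P_1/(p\,\sigma(p))$ is regular at
$t_0$. Its value $U:=B(t_0)$ has determinant one, and
$U^n=P_n(t_0)/p(t_0)^2$ is bounded for $n\ge1$. So $U^n$ is bounded for
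$n\in\Z$. For small $s\in E^u$ put
$$
Y(s):=\lim_{n\to\infty}B_n(t_0+L^{-n}s)\,U^{-n}
=\prod_{j\ge1}U^{j-1}B(t_0+L^{-j}s)\,U^{-j},
$$
with the factors ordered from left to right. They are $1+O(\theta^j|s|)$, so
the product converges. Its values are automorphisms of the algebra
$\mathrm{Mat}_r(\C)$, and
\begin{equation}
Y(Ls)=B(t_0+s)\,Y(s)\,U^{-1}.
\label{eq:Y}
\end{equation}

By (\ref{eq:newton}), the linear forms $s\mapsto v_{j,n}\cdot L^{-n}s$ on $E^u$
are bounded. Passing to a subsequence in (\ref{eq:sparse}), we obtain a finite
sum
$$
p(t_0)\,p(t_0+s)\,Y(s)=\sum_{\omega}C_\omega\,e^{2\pi i\,\omega(s)},
\qquad \omega\in(E^u)^* .
$$
Restriction to $E^u$ embeds $\Q^d$ in $(E^u)^*$. Indeed, if $v\in\Z^d$ vanishes
on $E^u$, then $M^nv\to0$, whence $v=0$. So the elements of $K_\C$ are
determined by their restrictions to $E^u$, and $Y$ splits uniquely into
components indexed by $(E^u)^*/\Q^d$.

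Let $\Sigma$ be the finite set of classes whose component is nonzero. The right
side of (\ref{eq:Y}) has the same set of classes, and the left side has
$M\Sigma$. So $M$ permutes $\Sigma$. For each $\omega$ that occurs we get
$(M^k-1)\omega\in\Q^d$ for some $k\ge1$. As $M^k-1$ is bijective both on
$\Q^d$ and on $(E^u)^*$, it follows that $\omega\in\Q^d$. Hence $Y$ has entries
in $K_\C$, and (\ref{eq:Y}) is an identity over $K_\C$.

The automorphism $U$ is inner, so it has an eigenvector $Z$ which is a matrix
of rank one. The column space $\ell(s)$ of $Y(s)Z$ is a line in $K_\C^r$, and
(\ref{eq:Y}) gives
$$
\ell(Ls)=A(t_0+s)\,\ell(s).
$$
Choose $N$ so that $\ell$ is $N\Z^d$-periodic. The orbit of $t_0$ in the finite
set $(t_0+\Z^d)/N\Z^d$ contains a periodic point $t_1$, say of period $k$. Then
$V(t):=\ell(t-t_1)$ satisfies $V(L^kt)=A_k(t)V(t)$. This contradicts our
assumption on $A$. \fb

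\section{Describing the elements of determinant one}
\label{sec:det}

After multiplication by a power of $y$, a nonzero element of $\Z\Gamma$ takes
the form
\begin{equation}
f=a_0+a_1y+\dots+a_ry^r,\qquad a_j\in\Z[\Lambda],\quad a_0a_r\ne0.
\label{eq:f}
\end{equation}
Let $A$ be its companion matrix, that is, the matrix for which the recurrence
\begin{equation}
\sum_{j=0}^ra_j(L^nt)\,u_{n+j}=0
\label{eq:rec}
\end{equation}
reads $(u_{n+1},\dots,u_{n+r})^{\sf T}=A(L^nt)\,(u_n,\dots,u_{n+r-1})^{\sf T}$.
The group von Neumann algebra of $\Gamma$ is $L^\infty(X)\rtimes_T\Z$, so the
formula for ergodic crossed products applies.

\begin{thm}[Deninger \cite{D2}]
\label{thm:D}
Let $\lambda_1,\dots,\lambda_r$ be the Lyapunov exponents of $A$, with
multiplicity. Then
$$
\log\det f=m(a_r)+\sum_i\max(\lambda_i,0)=m(a_0)+\sum_i\max(-\lambda_i,0).
$$
\end{thm}

The two expressions agree because $\sum\lambda_i=m(a_0/a_r)$. We can now state
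the main result.

\begin{thm}
\label{thm:main}
An element $f$ as in {\rm(\ref{eq:f})} has $\det f=1$ if and only if the
following two conditions hold.

{\rm (i)} The coefficients $a_0$ and $a_r$ are cyclotomic.

{\rm (ii)} There are $k\ge1$, $g\in K[y]$, elements $h_1,\dots,h_l\in K^\times$
and quotients $c_1,\dots,c_l$ of cyclotomic elements such that
\begin{equation}
g\,f=h_1(y^k-c_1)h_1^{-1}\cdots h_l(y^k-c_l)h_l^{-1}.
\label{eq:factor}
\end{equation}
In this case one can take $l\le r$. Moreover there is $P\in GL_r(K)$ such that
$\sigma^k(P)A_kP^{-1}$ is triangular, with quotients of cyclotomic elements on
the diagonal.
\end{thm}

Conjugating by a power of $y$, we may assume $a_j\in\Z[\Z^d]$. The case $r=0$
is Theorem \ref{thm:K}, so let $r\ge1$.

\medskip

\underline{Sufficiency.}

Fix a generic $t$. Let $y$ act on sequences $(u_n)_{n\ge0}$ by the shift, and
let a coefficient $a$ act by $u_n\mapsto a(L^nt)u_n$. Call $u$ slow if
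$|u_n|\le e^{o(n)}$. By (\ref{eq:birk}), multiplication by $h_i^{\pm1}$
preserves slow sequences. Since $m(c_i)=0$, the products of $n$ consecutive
values of $c_i$ along the $L^k$-orbits of $t,Lt,\dots,L^{k-1}t$, taken from the
initial point, have modulus $e^{o(n)}$. By variation of constants, $u$ is slow
whenever $(y^k-c_i)u$ is slow.

Every solution of (\ref{eq:rec}) is killed by the right side of
(\ref{eq:factor}), so it is slow. Hence all $\lambda_i\le0$. Theorem
\ref{thm:D} and (i) give $\log\det f=m(a_r)=0$.

\medskip

\underline{Necessity.}

Let $\det f=1$. All the terms in Theorem \ref{thm:D} are nonnegative, so
$m(a_0)=m(a_r)=0$ and all $\lambda_i=0$. Theorem \ref{thm:K} gives (i). Hence
\begin{equation}
A\in GL_r(\cO),\qquad \log\|A_n(t)^{\pm1}\|=o(n)\quad\text{for almost all }t.
\label{eq:A}
\end{equation}

Consider the left module $\mathcal N:=K[y]/K[y]f$. The column
$e=(1,y,\dots,y^{r-1})^{\sf T}$ is a basis over $K$, and $y^ne=A_ne$. In the
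basis $Pe$ the matrix of $y^n$ is $\sigma^n(P)A_nP^{-1}$. By taking
annihilators, the $y^k$-stable subspaces of $\mathcal N$ correspond to the
subspaces $V\subset K^r$ that satisfy (\ref{eq:red}).

Choose $k$ so that the length of $\mathcal N$ over $K[y^k]$ is as large as
possible, and take a composition series. Its factors stay simple when $k$ is
replaced by a multiple. Let $Pe$ be a basis adapted to the series, and let $A'$
be the matrix of $y^k$ on one factor. Its $n$-th iterate with respect to
$\sigma^k$ is a diagonal block of the block triangular matrix
$$
\sigma^{kn}(P)\,A_{kn}\,P^{-1}.
$$
The Galois group fixes $A$. So by (\ref{eq:birk}) and (\ref{eq:A}), every
conjugate of $A'$ has all its exponents equal to zero. Condition (b) of Theorem
\ref{thm:integral} holds for $A'$ and $M^k$, with $q$ a common denominator of
$P$ and $P^{-1}$. That theorem shows that the factor has dimension one. We
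obtain a complete $y^k$-stable flag
$$
0=\mathcal N_0\subset\mathcal N_1\subset\dots\subset\mathcal N_r=\mathcal N .
$$

Next we identify the diagonal entries. The ring $\overline\Z$ is a B\'ezout
domain. So greatest common divisors exist in $R$ \cite{GP}, and hence in $\cO$.
By (\ref{eq:A}) the free module $\mathcal M:=\bigoplus_{j<r}\cO y^j$ is stable
under $y$ and $y^{-1}$. Choose a generator $w_i$ of the line
$\bigwedge^i\mathcal N_i$ which lies in $\bigwedge^i\mathcal M$ and whose
coordinates have greatest common divisor one. Then
$Kw_i\cap\bigwedge^i\mathcal M=\cO w_i$. Applying $y^{\pm k}$ we get
$y^kw_i=\epsilon_iw_i$ with $\epsilon_i\in\cO^\times$, where $w_0=\epsilon_0=1$.
Choose $e_i\in\mathcal N_i$ with $w_{i-1}\wedge e_i=w_i$. Then
$$
y^ke_i\equiv c_ie_i\pmod{\mathcal N_{i-1}},\qquad
c_i:=\epsilon_i/\epsilon_{i-1}\in\cO^\times .
$$

By unique factorization in the rings $\overline\Q[N^{-1}\Z^d]$, a divisor in
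$R$ of a cyclotomic element is a constant times a cyclotomic element. The
constant is an algebraic integer, because the coefficients of a cyclotomic
element at the vertices of its Newton polytope are roots of unity. So $c_i$ is
an algebraic integer $\alpha_i$ times a quotient of cyclotomic elements. Every
conjugate of $c_i$ has Lyapunov exponent zero. By (\ref{eq:birk}) this says
that every conjugate of $\alpha_i$ has modulus one. Therefore $\alpha_i$ is a
root of unity, and the basis $(e_i)$ gives the required triangular form.

Finally, if $\eta\in\mathcal N_i$ and $\eta\equiv he_i$ modulo
$\mathcal N_{i-1}$ with $h\ne0$, then
$h(y^k-c_i)h^{-1}\eta\in\mathcal N_{i-1}$. So a product of at most $r$ such
factors kills $1\in\mathcal N$. This product lies in $K[y]f$, which is
(\ref{eq:factor}). \fb

\bigskip

{\bf Example}\quad Let $\Gamma=BS(1,2)$, so that $yx=x^2y$. The element
$$
y^2-(1+x)y+x+x^3=\bigl(y-x(1+ix)\bigr)\bigl(y-(1-ix)\bigr)
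$$
has determinant one.

On the other hand $f=y^2-xy-1$ satisfies (i), but $\det f>1$. Otherwise some
$A_k$ would have an invariant line. Its slope $z_0$ is $\infty$ or a rational
function of $u=x^{1/N}$. The slopes of its successive images satisfy
$$
z_{n+1}=x^{2^n}+1/z_n,\qquad z_{n+k}(u)=z_n(u^{2^k}).
$$
By the second relation, the lengths of the continued fractions of $z_n$ and of
$-1/z_n$ at $u=\infty$ are periodic in $n$. If some $z_n$ has a pole at
$\infty$, then so do all the later ones, and the length for $z_n$ grows by one
at each later step. If none has, then every $z_n$ vanishes at $\infty$. In that
case $-1/z_n=x^{2^n}-z_{n+1}$ shows that the length for $-1/z_n$ drops by one
at each step. Both cases are impossible. \fb

\bigskip

Hyperbolicity entered through the two families of holonomies in Section
\ref{sec:complex}. The proof does not cover matrices with eigenvalues of
modulus one, such as the one defining the Heisenberg group. It also gives no
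lower bound for the determinants that exceed one, so it leaves Lehmer's problem
for $\Gamma$ open.

\end{document}
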